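# What is the optimal shape of a body of revolution in Stokes flow?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a rigid body of given volume in a uniform Stokes flow and look for the shape that dissipates the least energy, that is, has the least drag. In 1973 Pironneau predicted that the best body of revolution is a spindle with constant vorticity on its wall and two conical tips of opening $120^\circ$. We prove this prediction. The competitors are all compact bodies of revolution without detached rings, with no assumption of regularity or convexity. A minimizer exists. Every minimizer is fore-and-aft symmetric, has a real analytic wall apart from two tips, and is tangent at each tip to a cone of opening $120^\circ$. The proof turns this fourth order problem into a sharp inequality for superharmonic functions in $\mathbb R^5$.

**Keywords:** shape optimization, Stokes flow, minimal drag, symmetry, free boundary

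**AMS classification:** primary: 49Q10, secondary: 76D07, 35R35, 31B15

## 1 Introduction

Minimizing the energy dissipated by a viscous fluid raises three questions: whether an optimal shape exists, which symmetries it has, and what it looks like. Henrot and Privat [11] ask them for a pipe. They obtain existence under a uniform cone condition and show that the cylinder is not optimal, but the optimal shape remains undetermined. See also [2] for axisymmetric pipes.

We study the same questions for the exterior flow, in the problem with which the subject began. A body of revolution of volume $V$ is held in a Stokes flow that is uniform at infinity and parallel to its axis. Pironneau [19] found that a regular optimal body must have vorticity of constant modulus on its wall. From a local analysis of this condition he predicted two conical ends of opening $120^\circ$. Bourot [3] and Montenegro-Johnson and Lauga [16] computed the shape, and Richardson [20] found an explicit candidate for the planar problem.

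To our knowledge this picture has not been proved. The difficulty is that neither the Stokes system nor the fourth order equation for the stream function has a maximum principle. Existence is known for a variant with Navier slip and control of the surface area [5]. Lamboley and Nahon [14] develop a regularity theory for a planar fourth order model, which they present as a first step towards Pironneau's problem. De Philippis, Hirsch and Nahon [7] prove that the flow past a minimizer among closed sets is Lipschitz. They record the shape with two tips as a conjecture, and any precise description of the boundary as open.

We prove the conjecture for bodies of revolution. An admissible body is any rotation invariant compact set whose connected components all meet the axis. We show that a minimizer exists. We then show that every minimizer, apart from pieces of the axis, is generated by an even, analytic profile that decreases strictly from the equator to two tips of opening $120^\circ$. We do not prove uniqueness, and we do not treat competitors that have rings or lack rotational symmetry.

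Following Payne and Pell [18], we regard the stream function as a function on $\mathbb R^5$. We bound the drag of an arbitrary body from below by duality, using as a test function the vorticity that the body would have if it satisfied Pironneau's condition. This leads to an inequality for superharmonic functions, where comparison arguments are available. The main point is that the extremals of this inequality are true Stokes flows, so that the bound is sharp. We study them by concentration-compactness [15], polarization [4] and the theory of the obstacle problem [6]. The tips are treated with a monotonicity formula in the spirit of Weiss [21] and of the planar formula in [8, 14].

Section 2 sets up the problem, proves existence and symmetry, and states the main theorem. Section 3 contains its proof. Section 4 compares the result with published computations and lists what remains open.

## 2 The shape optimization problem

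The viscosity and the speed at infinity are taken equal to $1$. For a compact set $K\subset\mathbb R^3$, let $\mathcal V(K)$ be the set of smooth divergence-free fields that vanish near $K$ and equal $\mathbf e_3$ outside a compact set. With $\varepsilon(\mathbf u)$ the symmetric part of $\nabla\mathbf u$, the dissipated energy is

$$J(K):=\inf_{\mathbf u\in\mathcal V(K)}2\int_{\mathbb R^3}|\varepsilon(\mathbf u)|^2=\inf_{\mathbf u\in\mathcal V(K)}\int_{\mathbb R^3}|\operatorname{curl}\mathbf u|^2 .$$

All minimizing sequences converge in energy to the same field, which we call the flow past $K$. For a Lipschitz body it is the solution of

$$-\Delta\mathbf u+\nabla p=0,\quad \operatorname{div}\mathbf u=0\ \text{ in }\mathbb R^3\setminus K,\qquad \mathbf u=0\ \text{ on }\partial K,\qquad \mathbf u\to\mathbf e_3\ \text{ at infinity},$$

and $J(K)$ is the drag. Note that $J(\lambda K)=\lambda J(K)$.

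For $V>0$, let $\mathcal O_V$ be the class of compact sets of volume $V$ that are invariant under rotations about the $x_3$ axis and whose connected components all meet this axis. It contains every simply connected body of revolution of volume $V$. Our problem is

$$\min\{J(K):\ K\in\mathcal O_V\}.\tag{2.1}$$

We write points of $\mathbb R^5$ as $X=(y,z)\in\mathbb R^4\times\mathbb R$, and put

$$\rho=|y|,\qquad w=\frac1\rho,\qquad G(X)=\frac1{8\pi^2|X|^3}.$$

The line $\{y=0\}$ is again called the axis. The function $G$ is the fundamental solution of $-\Delta$, and $w$ is superharmonic, with $-\Delta w=\rho^{-3}$. Integrals without a domain are over $\mathbb R^5$. For $K\in\mathcal O_V$ and for a compact set $F\subset\mathbb R^5$ we define

$$\widehat K=\{(y,z):(|y|,0,z)\in K\},\qquad \operatorname{Cap}(F)=\inf\Big\{\int(\Delta\zeta)^2:\ \zeta\in C_c^\infty(\mathbb R^5),\ \zeta=1\text{ near }F\Big\}.$$

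**Lemma 2.1.** *For $K\in\mathcal O_V$ we have $\int_{\widehat K}w^2=\pi V$ and $4\pi J(K)=\operatorname{Cap}(\widehat K)$.*

*Proof.* The first identity follows from polar coordinates. To a smooth function $\varphi(\rho,z)$ on $\mathbb R^5$ we associate the divergence-free field

$$\mathbf u_\varphi=\Big(-\frac{x_1}2\varphi_z,\ -\frac{x_2}2\varphi_z,\ \varphi+\frac\rho2\varphi_\rho\Big),\qquad \rho=(x_1^2+x_2^2)^{1/2},\quad z=x_3 .$$

With $\mathbf e_\theta$ the azimuthal unit vector, a direct computation gives

$$\operatorname{curl}\mathbf u_\varphi=-\frac\rho2\,\Delta\varphi\ \mathbf e_\theta,\qquad \int_{\mathbb R^3}|\operatorname{curl}\mathbf u_\varphi|^2=\frac1{4\pi}\int(\Delta\varphi)^2.\tag{2.2}$$

A competitor $\zeta$ for $\operatorname{Cap}(\widehat K)$ can be averaged over $O(4)$ without increasing its energy, and then $\mathbf u_{1-\zeta}\in\mathcal V(K)$.

Conversely, a field $\mathbf u\in\mathcal V(K)$ can be averaged over $O(2)$, which makes it axisymmetric and free of swirl. Then $\mathbf u=\mathbf u_\varphi$, where $\varphi=2\int_0^1s\,u_3(s\rho,0,z)\,ds$ is smooth on $\mathbb R^5$. The stream function $\psi=\rho^2\varphi/2$ vanishes on the axis and is locally constant wherever $\mathbf u$ vanishes. Every component of a small tubular neighbourhood of $K$ meets the axis, so $\psi=0$ near $K$. In the same way $\psi=\rho^2/2$ outside a ball. Hence $1-\varphi$ competes for $\operatorname{Cap}(\widehat K)$. ∎

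We shall use two classical facts of potential theory.

**(F1)** [1, Chapter 5]. For a compact set $F$, let $h_F$ be the balayage of $w$ on $F$, that is, the lower semicontinuous regularization of the infimum of the nonnegative superharmonic functions that are at least $w$ on $F$. Then $h_F=G*\nu$ for a finite measure $\nu\ge0$ carried by $F$. Moreover $h_F\le w$, with equality on $F$ outside a polar set. Polar sets in $\mathbb R^5$ have Hausdorff dimension at most $3$.

**(F2)** [9, 1.III.7]. Let $p,k_1,k_2$ be nonnegative superharmonic functions on an open set, with $p\le k_1+k_2$. Then $p=p_1+p_2$, where each $p_i$ is nonnegative and superharmonic and $p_i\le k_i$.

We also note that if $h$ is superharmonic on $\mathbb R^5$ and $0\le h\le w$, then the measure $\nu=-\Delta h$ does not charge the axis. Indeed, on a ball $B_s$ centred on the axis we have $w\ge h\ge cs^{-3}\nu(B_s)$, so $\nu(B_s)\le Cs^2$.

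Now consider the convex set

$$\mathcal P=\{h=G*\nu:\ \nu\ge0\text{ a finite measure},\ h\le w\},\qquad m(h):=\nu(\mathbb R^5),$$

and the constant

$$\Lambda:=\sup_{h\in\mathcal P,\ h\ne0}\ m(h)^{-3/2}\int h^2 .\tag{2.3}$$

The set $\mathcal P$ and the quotient are invariant under translations in $z$ and under the scaling $h\mapsto\lambda h(\lambda\,\cdot)$, which divides $m$ by $\lambda^2$. A function that attains the supremum is called an *extremal*.

**Lemma 2.2.** *(i) For $5/3<p<3$ and $h\in\mathcal P$ we have $\int h^p\le C_p\,m(h)^{(5-p)/2}$. In particular $0<\Lambda<\infty$.*

*(ii) If $h_n\in\mathcal P$, $m(h_n)=1$ and $\int h_n^2\to\Lambda$, then after translations in $z$ a subsequence converges in $L^2(\mathbb R^5)$ to an extremal of mass $1$.*

*Proof.* (i) By scaling we may assume $m(h)=1$. The weak estimate $|\{h>s\}|\le Cs^{-5/3}$ and the bound $h\le w$ give

$$\int_{\rho>\delta}h^p\le\int_{h\le1/\delta}h^p\le C_p\,\delta^{5/3-p},\qquad \int_{\rho<\delta}h^p\le\int_{\rho<\delta}h\,\rho^{1-p}\le C_p\,\delta^{3-p}.\tag{2.4}$$

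For the last inequality we integrate $G$ in $z$, which gives $c|y-y'|^{-2}$, and use

$$\int_{|y|<\delta}|y-y'|^{-2}|y|^{1-p}\,dy\le\int_{|y|<\delta}|y|^{-1-p}\,dy .$$

(ii) By (2.4), for a small fixed $\delta$ the region $\delta<\rho<1/\delta$ carries at least half of $\int h_n^2$. Since $h_n\le1/\delta$ there, $\int_{\rho<1/\delta}h_n^{3/2}\ge c$. Let $Q_k=\{\rho<1/\delta,\ k<z<k+1\}$. For $Y=(y',z')$ we have

$$\|G(\cdot-Y)\|_{L^{3/2}(Q_k)}\le C(1+|k-z'|)^{-3},$$

so $\sum_k\|h_n\|_{L^{3/2}(Q_k)}\le C$. Hence one of these norms is bounded below, and we translate so that it is the one with $k=0$.

Along a subsequence, the measures $\nu_n$ converge vaguely to some $\nu$ and $h_n\to h=G*\nu$ in $L^1_{\rm loc}$. The convergence holds in $L^2_{\rm loc}$ because $h_n\le w$. Thus $h\in\mathcal P$ and $\theta:=m(h)\in(0,1]$.

Split $\nu_n$ into its restrictions to $B_R$, $B_L\setminus B_R$ and $B_L^c$. Their potentials $h_n^1,h_n^2,h_n^3$ belong to $\mathcal P$. Since $G*G=c/|X|$, we have $\int h_n^1h_n^3\le C/(L-R)$. Apply (2.3) to each piece and let $n$, then $L$, then $R$ tend to infinity. This gives

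$$\Lambda\le\Lambda\big(\theta^{3/2}+(1-\theta)^{3/2}\big),$$

so $\theta=1$. By (i), the part of $\nu_n$ outside a large ball $B_R$ therefore has a potential that is uniformly small in $L^2$. The potential of the other part is at most $C|X|^{-3}$ outside $B_{2R}$. Hence $h_n\to h$ in $L^2$. ∎

The constant $\Lambda$ bounds the drag of every admissible body from below.

**Proposition 2.3.** *Let $F\subset\mathbb R^5$ be compact, with $a:=\int_Fw^2>0$. Then*

$$\operatorname{Cap}(F)\ge\tfrac13(4/\Lambda)^{4/3}a^{1/3}.\tag{2.5}$$

*If equality holds, then $h_F$ is an extremal.*

*Proof.* Let $h=h_F=G*\nu$ and $m=m(h)>0$. If $\zeta\in C_c^\infty$ equals $1$ near $F$, then

$$m=\int\zeta\,d\nu=-\int_{F^c}h\,\Delta\zeta .$$

By the Cauchy–Schwarz inequality, and since $h=w$ a.e. on $F$,

$$m^2\le\operatorname{Cap}(F)\Big(\int h^2-a\Big)\le\operatorname{Cap}(F)\,(\Lambda m^{3/2}-a).$$

With $x=\Lambda m^{3/2}>a$, this gives $\operatorname{Cap}(F)\ge\Lambda^{-4/3}x^{4/3}/(x-a)$. The right side is smallest at $x=4a$, which proves (2.5). Equality forces $\int h^2=\Lambda m^{3/2}$. ∎

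To see that (2.5) is sharp, we write the optimality condition for (2.3). By Hölder's inequality, for $g\in L^2\cap L^{11/4}$ the function $G*g$ is continuous, tends to $0$ at infinity, and satisfies

$$\|G*g\|_\infty\le C\big(\|g\|_2+\|g\|_{11/4}\big).\tag{2.6}$$

**Proposition 2.4.** *Let $h=G*\nu$ be an extremal. Put $m=m(h)$, $E=\int h^2$ and $t=3E/(4m)$. There is a compact set $S\subset\{G*h\ge t\}$, which we call the contact set of $h$, with the following properties.*

1. *The function $U=G*(h\mathbf 1_{S^c})$ satisfies $U\le t$ and $S=\{U=t\}$.*
2. *The measure $\nu$ is carried by $S$, $h=w$ a.e. on $S$, and $h<w$ outside $S$.*
3. *$\int_Sw^2=E/4$, and $\mathbb R^5\setminus S$ is connected.*

*Proof.* For $g\in\mathcal P$, apply (2.3) to $h+s(g-h)$ and differentiate at $s=0^+$. This gives

$$\int hg-t\,m(g)\le E-tm=E/4 .\tag{2.7}$$

Let $N=G*h$, and let $N_1$ be the least nonnegative superharmonic majorant of the continuous function $N-t$. By Poisson modification, $N_1$ is harmonic in the open set $\{N_1>N-t\}$. Apply (F2) to $N\le N_1+t$. The first summand obtained is at least $N-t$, so it equals $N_1$. Thus $U:=N-N_1$ is nonnegative, superharmonic and at most $t$.

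It follows that $N_1=G*\lambda$ and $U=G*(h-\lambda)$ with $0\le\lambda\le h$. So $U$ is continuous, tends to $0$ at infinity, and lies in $W^{2,3}_{\rm loc}$. The set $S:=\{U=t\}$ is compact and contained in $\{N\ge t\}$. We have $\lambda=0$ outside $S$ and $\Delta U=0$ a.e. on $S$. Hence $\lambda=h\mathbf 1_S$, which proves 1.

For $g=G*\nu_g\in\mathcal P$, Fubini's theorem now gives

$$\int hg-t\,m(g)=\int_Shg-\int(t-U)\,d\nu_g .\tag{2.8}$$

For $g=h_S$ the right side is $\int_Shw$. By (2.7), this does not exceed the value for $g=h$, that is,

$$\int_Sh(w-h)+\int(t-U)\,d\nu\le0 .$$

Both integrands are nonnegative and $h>0$. Therefore $h=w$ a.e. on $S$, and $\nu$ is carried by $S$. Outside $S$, the function $w-h$ is nonnegative and strictly superharmonic, hence positive. This proves 2.

Taking $g=h$ in (2.8) gives $\int_Sw^2=E/4$. Finally, the minimum principle would give $U\ge t$ in any bounded component of $S^c$, so there is no such component. ∎

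We turn to symmetry. Call a half-space $H=\{X\cdot e<\lambda\}$ *admissible* if $\lambda>0$ and the unit vector $e$ is either parallel or orthogonal to the axis. Let $\sigma$ be the reflection across $\partial H$, and write $h^\sigma=h\circ\sigma$. On $H$ we have $w^\sigma\le w$ and $|\sigma X|>|X|$. The polarization $h^H$ is $\max(h,h^\sigma)$ on $H$ and $\min(h,h^\sigma)$ elsewhere. A maximum of superharmonic functions need not be superharmonic, but for extremals this difficulty disappears.

**Lemma 2.5.** *If $h$ is an extremal and $H$ is admissible, then $h^H$ coincides a.e. with an extremal of the same mass.*

*Proof.* Let $h=G*\nu$. Put $Y^*=\sigma Y$ for $Y\in H$ and $Y^*=Y$ otherwise. The function $b(X)=\int G(X-Y^*)\,d\nu(Y)$ is harmonic in $H$. The Green function of $H$ is $G(X-Y)-G(X-\sigma Y)$. Hence on $H$

$$h=b+p,\qquad h^\sigma=b+p',$$

where $p$ and $p'$ are the Green potentials of $\nu|_H$ and $(\sigma_\#\nu)|_H$. Both are at most the superharmonic function $w-b$. So

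$$p+p'\le\min(p,p')+(w-b).$$

By (F2), $p+p'=p_1+p_2$ with $p_1\le\min(p,p')$ and $p_2\le w-b$. The $p_i$ are Green potentials of measures $\nu_i$ on $H$, with $\nu_1+\nu_2=(\nu+\sigma_\#\nu)|_H$.

Let $\tilde\nu=\nu_2+\sigma_\#\nu_1+\nu|_{\partial H}$ and $\tilde h=G*\tilde\nu$. The measures $\tilde\nu$ and $\nu$ have the same image under $Y\mapsto Y^*$, hence the same mass and the same function $b$. Thus on $H$

$$\tilde h=b+p_2\le w,\qquad \tilde h^\sigma=b+p_1\le\min(h,h^\sigma)\le w^\sigma,\qquad \tilde h+\tilde h^\sigma=h+h^\sigma .$$

So $\tilde h\in\mathcal P$ and $\int\tilde h^2\ge\int h^2$. The last inequality is strict unless $\tilde h^\sigma=\min(h,h^\sigma)$ a.e. on $H$. Since $h$ is an extremal, $\tilde h=h^H$ a.e. ∎

We call a function *monotone* if it depends only on $\rho$ and $|z|$ and is nonincreasing in each of them.

**Proposition 2.6.** *(i) There is a monotone extremal.*

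*(ii) If $h=G*\nu$ is an extremal and $\nu$ has its barycentre at $0$, then some monotone extremal coincides with $h$ outside a ball.*

*(iii) If an extremal $h$ is monotone, so is $U$. In particular, if $S$ contains a point, it contains all points with no larger $\rho$ and no larger $|z|$.*

*Proof.* Let $\mathcal E$ be a nonempty set of extremals of equal mass that is closed in $L^2$ and stable under admissible polarizations. We claim that $\mathcal E$ contains a monotone function.

Maximize $I(g)=\int g\,e^{-|X|^2}$ over $\mathcal E$. By Lemma 2.2, a maximizing sequence converges up to translations. The translations stay bounded, since otherwise $I$ would tend to $0$. So there is a maximizer $g$. We have $I(g^H)>I(g)$ unless $g^H=g$ a.e. Hence $g\ge g^\sigma$ on every admissible $H$, and also in the limit $\lambda=0$. This means that $g$ is monotone.

For (i), take for $\mathcal E$ the set of all extremals of mass $1$.

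For (ii), take the set of extremals that coincide with $h$ outside some ball. They have the same $m$, $E$ and $t$. We check the two required properties.

- *Closedness.* If $g_n\in\mathcal E$ converges in $L^2$, its limit is an extremal of mass $m$ by Lemma 2.2, and the convergence also holds in $L^{11/4}$. By (2.6) and Proposition 2.4, the contact sets stay in a fixed ball containing that of $h$. Outside this ball $g_n=h$ by analyticity, so the limit belongs to $\mathcal E$.
- *Stability.* For $g\in\mathcal E$ we have $g=mG+O(|X|^{-5})$ at infinity. Hence $g>g^\sigma$ near the point $-Te$ when $T$ is large, and $g^H=g$ there. Both functions are extremals, so both are harmonic outside a ball. They therefore coincide outside that ball.

For (iii), let $H$ be admissible and $O=\{X\in H:U^\sigma>U\}$. In $O$ we have $U<t$, so $-\Delta U=h\ge h^\sigma\ge-\Delta U^\sigma$. Thus $U^\sigma-U$ is subharmonic in $O$, and it vanishes on $\partial O$ and at infinity. Hence $O$ is empty. ∎

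We can now prove existence.

**Theorem 2.7.** *Problem (2.1) has a solution, and*

$$\min_{\mathcal O_V}J=\kappa V^{1/3},\qquad \kappa=\frac{\pi^{1/3}}{12\pi}\Big(\frac4\Lambda\Big)^{4/3}.$$

*More precisely, the contact set of any monotone extremal is $\widehat K$ for a body $K$ that is optimal for its volume. The flow past $K$ is $\mathbf u_\varphi$ with $\varphi=1-U/t$.*

*Proof.* Lemma 2.1 and Proposition 2.3 give $J\ge\kappa V^{1/3}$ on $\mathcal O_V$. Let $h$ be a monotone extremal. By Proposition 2.6, $S=\widehat K$ for an admissible body $K$. By Proposition 2.4, with $a=\int_Sw^2=E/4$,

$$\int(\Delta\varphi)^2=\frac{3E}{4t^2}=\frac{4m^2}{3E}=\tfrac13(4/\Lambda)^{4/3}a^{1/3}.\tag{2.9}$$

It remains to approximate $1-\varphi$ in energy by competitors for $\operatorname{Cap}(S)$.

We have $\varphi\ge0$ and $\varphi\in W^{2,3}_{\rm loc}$. Since $U=c|X|^{-1}*\nu-G*(h\mathbf 1_S)$, we also have $D^kU=O(|X|^{-1-k})$ at infinity. For $\delta>0$, an integration by parts gives

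$$\int\frac{|\nabla\varphi|^4}{(\varphi+\delta)^2}=\int\frac{\operatorname{div}(|\nabla\varphi|^2\nabla\varphi)}{\varphi+\delta}\le C\Big(\int\frac{|\nabla\varphi|^4}{(\varphi+\delta)^2}\Big)^{1/2}\|D^2\varphi\|_2 .$$

Hence $|\nabla\varphi|^2/\varphi\in L^2(\{\varphi>0\})$.

Take a smooth function $T$ with $T(s)=0$ for $s\le1$ and $T(s)=s$ for $s\ge2$, and put $\varphi_\epsilon=\epsilon T(\varphi/\epsilon)$. This function vanishes near $S$, and

$$|\Delta\varphi_\epsilon-\Delta\varphi|\le C\big(|\Delta\varphi|+|\nabla\varphi|^2/\varphi\big)\mathbf 1_{\{0<\varphi<2\epsilon\}}\longrightarrow0\quad\text{in }L^2 .$$

Cutting off $1-\varphi_\epsilon$ at radius $L$ changes its energy by $O(1/L)$, and a mollification then gives the required competitors. So equality holds in (2.5), and by (2.2) the flow past $K$ is $\mathbf u_\varphi$. A dilation adjusts the volume. ∎

Our main theorem describes all the solutions.

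**Theorem 2.8.** *Let $K$ be a solution of (2.1). After a translation along the axis, $K$ is the union of a subset of the axis and a body*

$$K_*=\big\{x:\ |x_3|\le\ell,\ (x_1^2+x_2^2)^{1/2}\le r(x_3)\big\}$$

*with the following properties.*

1. *The profile $r$ is even and continuous on $[-\ell,\ell]$. It is positive and real analytic on $(-\ell,\ell)$, and $r'<0$ on $(0,\ell)$.*
2. *The two ends are conical tips of opening $120^\circ$:*
$$\lim_{\delta\to0^+}\frac{r(\ell-\delta)}{\delta}=\sqrt3 .$$
3. *The flow $\mathbf u$ past $K$ is smooth up to $\partial K_*$, except at the tips. On this wall $|\operatorname{curl}\mathbf u|^2=J(K)/(3V)$. Outside $K_*$ we have $|\operatorname{curl}\mathbf u|^2<J(K)/(3V)$ and $u_3>0$.*

## 3 Proof of the main theorem

Until Section 3.5, $h$ is a monotone extremal, scaled so that $t=1$. The function $\varphi=1-U$ then satisfies

$$\varphi\ge0,\qquad S=\{\varphi=0\},\qquad \Delta\varphi=h\mathbf 1_{S^c},\qquad \Delta h=0\text{ in }S^c,\qquad h=w\text{ a.e. on }S.\tag{3.1}$$

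We write $\Gamma$ for the part of $\partial S$ off the axis, and $R>0$ for the maximum of $\rho$ on $S$. Off the axis, $h$ is locally bounded and $\varphi$ is $C^1$.

### 3.1 Regularity of the free boundary

The derivative $\partial_{y_1}\varphi$ is nonnegative in the connected open set $\{y_1>0\}\setminus S$. It is superharmonic there, because $\partial_{y_1}h\le0$. It does not vanish identically, since $\varphi<1$ and $\varphi\to1$ at infinity. The same argument applies to $\partial_z\varphi$. Hence

$$\partial_{y_1}\varphi>0\ \text{ in }\{y_1>0\}\setminus S,\qquad \partial_z\varphi>0\ \text{ in }\{z>0\}\setminus S,\tag{3.2}$$

and both functions are superharmonic in these sets.

A *blow-up* of $\varphi$ at $X_1\in\Gamma$ is a subsequential limit of $s^{-2}\varphi(X_1+s\,\cdot)$ as $s\to0$. Blow-ups exist and grow at most quadratically, by Harnack's inequality.

Let $e_1$ be the unit vector of the $y_1$ direction, and let $X_0=Re_1\in\Gamma$. The half-space $\{y_1>R\}$ does not meet $S$. Hopf's lemma applied to $\partial_{y_1}\varphi$ gives $\varphi(X_0+se_1)\ge cs^2$ for small $s>0$. On the other hand $\varphi(X_0-se_1)=0$. Since quadratic forms are even, we conclude that

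$$\text{no blow-up of }\varphi\text{ at }X_0\text{ is a quadratic form.}\tag{3.3}$$

**Lemma 3.1.** *The set $S$ has positive density at each of its points off the axis, except possibly on the sphere $\{\rho=R,\ z=0\}$. Off the axis, $h$ is locally Hölder continuous and equals $w$ everywhere on $S$.*

*Proof.* The function $h$ is lower semicontinuous, and at every point it is the limit of its mean values. Hence every point $X$ off the axis is a Lebesgue point of $h$, with value $h(X)$.

Suppose that $S\cap\{\rho>\rho_1\}\subset\{z=0\}$ for some $\rho_1<R$. Then $\Delta\varphi=h$ a.e. near $X_0$. A blow-up at $X_0$ is thus nonnegative, vanishes at $0$, grows at most quadratically and has constant Laplacian. It is a quadratic form, contrary to (3.3).

So $S$ contains points with $z\neq0$ and $\rho$ arbitrarily close to $R$. The density statement now follows from Proposition 2.6 (iii). By the Lebesgue point property, $h=w$ everywhere on $S\cap\{0<\rho<R\}$.

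Let $k=w-h\ge0$, so that $-\Delta k\le\rho^{-3}$. Fix $X_1\in S$ off the axis, and let $M(s)$ be the supremum of $k$ on $B_s(X_1)$, for small $s$. The ball $B_{s/2}(X_1)$ contains a flat four-dimensional disc $D$ of radius $s/8$ that lies in $S\cap\{0<\rho<R\}$. For a suitable $C$, the function

$$M(s)-k+C(s^2-|X-X_1|^2)$$

is nonnegative and superharmonic in $B_s(X_1)$, and it is at least $M(s)$ on $D$. Comparing it with the capacitary potential of $D$ in $B_s(X_1)$ gives

$$M(s/2)\le(1-c)M(s)+Cs^2,$$

with $c>0$ universal. Thus $k\le C\operatorname{dist}(\cdot,S)^\alpha$ for some $\alpha>0$, locally uniformly off the axis. Interior estimates for $-\Delta k=\rho^{-3}$ in $S^c$ finish the proof. ∎

**Proposition 3.2.** *The set $\Gamma$ is a real analytic hypersurface with $S$ on one side. The functions $\varphi$ and $h$ are smooth up to $\Gamma$ from the other side.*

*Proof.* By Lemma 3.1, near $\Gamma$ the function $\varphi$ solves an obstacle problem with a positive Hölder continuous right side. For such problems Caffarelli's alternative holds; see [6] and, for Hölder data, [10]. At each free boundary point, either the blow-ups are nonzero quadratic forms, or the free boundary is nearby a $C^{1,\beta}$ hypersurface with the contact set on one side.

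The first case is impossible at a point where $S$ has positive density. On the sphere $\{\rho=R,\ z=0\}$ it is excluded by (3.3). So $\Gamma$ is locally $C^{1,\beta}$.

Since $h=w$ on $\Gamma$, Schauder theory shows that $h$ is $C^{1,\beta}$ up to $\Gamma$. The first derivatives of $\varphi$ vanish on $\Gamma$ and have locally bounded Laplacian, so $\varphi$ is $C^{2,\beta}$ up to $\Gamma$. If $n$ is the unit normal pointing out of $S$, then

$$D^2\varphi=w\,n\otimes n\quad\text{on }\Gamma.\tag{3.4}$$

By [12, Theorem 1], if $\Delta\varphi$ is positive and $C^{k,\beta}$ up to $\Gamma$ with $k\ge1$, then $\Gamma$ is $C^{k+1,\beta}$. Schauder theory then gives $h\in C^{k+1,\beta}$. By induction, $\Gamma$, $h$ and $\varphi$ are smooth.

For analyticity we use the hodograph method of [12, 13]. Choose orthonormal coordinates $(X',X_5)$ with $n=e_5$ at a given point of $\Gamma$, and put $v=\partial_5\varphi$. By (3.4), $Y=(X',v)$ is a local coordinate system that sends $\Gamma$ to $\{Y_5=0\}$. Also by (3.4), $|\nabla v|^2=w\,\partial_5v$ on $\Gamma$.

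Write $X_5=\Psi(Y)$ and $h=\Theta(Y)$. The coefficients $a^{jk}=\nabla Y_j\cdot\nabla Y_k$ are elliptic and are analytic functions of $\nabla\Psi$. The equations $\Delta X_5=0$, $\Delta h=0$ and $\Delta v=\partial_5h$ give

$$a^{jk}\Psi_{jk}+\Theta_5=0,\qquad a^{jk}\Theta_{jk}+\Theta_5^2/\Psi_5=0\qquad\text{for }Y_5>0,$$

$$w(Y',\Psi)\,\Psi_5=1+|\nabla'\Psi|^2,\qquad \Theta=w(Y',\Psi)\qquad\text{for }Y_5=0 .$$

The principal part of this system is diagonal. At the given point $\nabla'\Psi=0$, so the principal parts of the linearized boundary conditions are $\dot\Psi_5=0$ and $\dot\Theta=(\partial_5w)\dot\Psi$. This is a Neumann condition for $\dot\Psi$ followed by a Dirichlet condition for $\dot\Theta$, so the complementing condition holds. Smooth solutions of such analytic elliptic boundary problems are analytic up to the boundary [17, Section 6.8]. Hence $\Psi(\cdot,0)$ is analytic. ∎

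### 3.2 Analysis of the profile

Let $[-\ell,\ell]$ be the projection of $S$ on the axis, and let $r(z)$ be the largest value of $\rho$ on $S$ at height $z$. Then $S=\{|z|\le\ell,\ \rho\le r(z)\}$, and $r$ is even and nonincreasing on $[0,\ell]$.

**Lemma 3.3.** *The function $r$ satisfies item 1 of Theorem 2.8, and $r(\pm\ell)=0$.*

*Proof.* Apply Hopf's lemma on $\Gamma$ to the two functions in (3.2), and use (3.4). This gives $n_\rho>0$ on $\Gamma$, and $n_z>0$ on $\Gamma\cap\{z>0\}$.

A jump of $r$, or a positive value of $r(\ell)$, would produce a piece of $\Gamma$ with $n_\rho=0$. So $r$ is continuous and $r(\ell)=0$. Wherever $r>0$, it is analytic and $r'=-n_z/n_\rho$.

Suppose that $r(z_1)=0$ for some $z_1\in[0,\ell)$. Then $S\cap\{z>z_1\}$ lies in the axis, which $-\Delta h$ does not charge. So $h$ is harmonic in $\{z>z_1\}$, and $\varphi$ is analytic there. Since $\varphi$ vanishes on a segment of the axis, it vanishes on the whole half-axis. This contradicts $\varphi\to1$ at infinity. ∎

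### 3.3 An auxiliary function

Let $P=(0,\ell)$ and $P'=(0,-\ell)$ be the two ends of $S$. For $\delta>0$ put

$$\varphi_\delta(X)=\delta^{-1}\varphi(P+\delta X),\qquad h_\delta(X)=\delta\,h(P+\delta X).$$

We have $\varphi_\delta\ge0$, $\varphi_\delta(0)=0$ and $0\le\Delta\varphi_\delta\le h_\delta\le w$. Moreover $w\in L^3_{\rm loc}$ and $3>5/2$. Harnack's inequality, the Calderón–Zygmund estimates and the superharmonicity of $h_\delta$ show that, uniformly in $\delta$,

$$\varphi_\delta\text{ is bounded in }W^{2,3}_{\rm loc}\subset W^{1,6}_{\rm loc},\qquad h_\delta\text{ is bounded in }L^2_{\rm loc}\cap W^{1,6/5}_{\rm loc}.\tag{3.5}$$

By symmetry the same bounds hold at $P'$.

Write $X=P+e^s\theta$, with $s\in\mathbb R$ and $\theta$ in the unit sphere $\Sigma$ of $\mathbb R^5$. Define $f$ and $g$ on $\mathbb R\times\Sigma$ by $\varphi=e^sf$ and $h=e^{-s}g$. In this subsection a prime denotes $\partial_s$, the operators $\nabla$, $\operatorname{div}$ and $\Delta$ act on $\Sigma$, and $\langle\cdot\rangle$ denotes the integral over $\Sigma$. The system (3.1) becomes

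$$q:=f''+5f'+4f+\Delta f=g\mathbf 1_{S^c},\qquad g''+g'-2g+\Delta g=0\ \text{ in }S^c .\tag{3.6}$$

On $S$ we have $g=w(\theta)$, which does not depend on $s$. We introduce the following distribution in the variable $s$:

$$W=\frac d{ds}\langle f'q\rangle+\Big\langle q(\Delta f+4f-f'')-\tfrac12g^2+6f'f''+12f'^2-12f^2+3|\nabla f|^2\Big\rangle .$$

**Lemma 3.4.** *On the whole real line,*

$$W'=6\,\big\langle f''^2+|\nabla f'|^2+f'^2\big\rangle .$$

*Proof.* In $S^c$, multiply the first equation of (3.6) by $g'$ and the second by $f'$, and add. This gives

$$\big(f'g'-\nabla f\cdot\nabla g+4fg\big)'+\operatorname{div}(f'\nabla g+g'\nabla f)-gg'+6(f'g'-f'g)=0 .$$

Integrate over $S^c$ against $\zeta=\eta(s)\chi_\epsilon$. Here $\eta\in C_c^\infty(\mathbb R)$, and $\chi_\epsilon$ is a standard cut-off that vanishes in $B_{\epsilon/2}(P')$ and equals $1$ outside $B_\epsilon(P')$. On the support of $\zeta$, all functions are smooth up to $\Gamma$.

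The first two terms produce no boundary contribution, because $f$ and its first derivatives vanish on $\Gamma$. For a.e. $\theta$, the function $s\mapsto g$ is locally Lipschitz and has zero derivative a.e. on $S$. So the third term contributes $\frac12\int_{\mathbb R\times\Sigma}\zeta'g^2$.

By (3.5) at $P'$ and scaling, the terms containing derivatives of $\chi_\epsilon$ are $O(\epsilon^{-1}\epsilon^3)$. Letting $\epsilon\to0$, we obtain in the sense of distributions

$$\frac d{ds}\Big\langle f'g'-\nabla f\cdot\nabla g+4fg-\tfrac12g^2\Big\rangle+6\langle f'g'-f'g\rangle=0 .\tag{3.7}$$

The function $f$ and its first and second derivatives vanish a.e. on $S$. So $g$ may be replaced by $q$ whenever it is multiplied by one of them. Integrations by parts, justified by (3.5) and approximation of $f$, give

$$\langle f'g'\rangle=\frac d{ds}\langle f'q\rangle-\langle f''q\rangle,\qquad -\langle\nabla f\cdot\nabla g\rangle=\langle q\,\Delta f\rangle,$$

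$$\langle f''q\rangle=\frac d{ds}\Big\langle\tfrac52f'^2+4ff'+f'\Delta f\Big\rangle+\big\langle f''^2+|\nabla f'|^2-4f'^2\big\rangle,$$

$$\langle f'q\rangle=\frac d{ds}\Big\langle\tfrac12f'^2+2f^2-\tfrac12|\nabla f|^2\Big\rangle+5\langle f'^2\rangle .$$

Combine these identities, and expand $f'q=f'f''+5f'^2+4ff'+f'\Delta f$ in the term $\frac d{ds}\langle f'q\rangle$. We get

$$\langle f'g'-f'g\rangle=\frac d{ds}\Big\langle f'f''+2f'^2-2f^2+\tfrac12|\nabla f|^2\Big\rangle-\big\langle f''^2+|\nabla f'|^2+f'^2\big\rangle .$$

Substituting in (3.7) proves the lemma. ∎

Thus $W$ is a nondecreasing function. Fix $\eta\in C_c^\infty(0,\log2)$ with $\eta\ge0$ and $\int\eta=1$, and let $A=B_2\setminus\overline{B_1}$. The definition of $W$ gives

$$\Big|\int_{\mathbb R}\eta(s-\log\delta)\,W(s)\,ds\Big|\le C\big(\|\varphi_\delta\|_{H^2(A)}^2+\|h_\delta\|_{L^2(A)}^2\big).\tag{3.8}$$

The right side is bounded by (3.5). It tends to $0$ as $\delta\to\infty$, by the decay of $U$ and $h$. Therefore

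$$W(+\infty)=0,\qquad 6\int_{\mathbb R}\langle f'^2\rangle\,ds\le-W(-\infty)<\infty .\tag{3.9}$$

### 3.4 The angle at the tips

**Proposition 3.5.** *We have $r(\ell-\delta)/\delta\to\sqrt3$ as $\delta\to0^+$.*

*Proof.* Take any sequence $\delta\to0$. We may pass to a subsequence along which the following limits exist.

- By Helly's theorem, $r(\ell+\delta z)/\delta$ converges for every $z<0$ to a nonincreasing function $r_0(z)\in[0,\infty]$.
- The functions $h_\delta$ converge in $L^2_{\rm loc}$ to a superharmonic function $h_0$, with $0\le h_0\le w$.
- The functions $\varphi_\delta$ converge locally uniformly to a function $\varphi_0\ge0$, with $\varphi_0(0)=0$.

Let $S_0=\{z<0,\ \rho<r_0(z)\}$. The characteristic functions of $(S-P)/\delta$ converge a.e. to that of $S_0$. Hence $\Delta\varphi_\delta\to h_0\mathbf 1_{S_0^c}$ in $L^2_{\rm loc}$, and $\varphi_\delta\to\varphi_0$ in $H^2_{\rm loc}$.

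We have $h_0=w$ a.e. on $S_0$. By the monotonicity of $r$, the function $h_0$ is harmonic outside the union of $\overline{S_0}$ and the axis. Since $-\Delta h_0$ does not charge the axis, $h_0$ is harmonic outside $\overline{S_0}$. Finally, (3.9) shows that $\varphi_0$ is homogeneous of degree one.

*The limit is not a cusp.* Suppose $r_0\equiv0$. Then $h_0$ is harmonic on $\mathbb R^5$ and $0\le h_0\le w$, so $h_0=0$. Next, $\varphi_0$ is harmonic, nonnegative and zero at the origin, so $\varphi_0=0$. By (3.8), $W(-\infty)=0$. Then (3.9) gives $f'\equiv0$, so $\varphi$ is homogeneous of degree one about $P$. This contradicts $\varphi\to1$ at infinity.

*The limit is a cone.* We now know that $S_0$ has positive measure, so $h_0>0$ everywhere. Since $\Delta\varphi_0=h_0\mathbf 1_{S_0^c}$ is homogeneous, $S_0$ is a cone up to a null set. Let $\vartheta$ be the angle with the positive $z$ axis. As $r_0$ is monotone, $S_0=\{\vartheta>\vartheta_0\}$ for some $\vartheta_0\in[\pi/2,\pi)$.

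In $\{\vartheta<\vartheta_0\}$, the function $h_0$ is harmonic, invariant under $O(4)$ and homogeneous of degree $-1$. The corresponding differential equation in $\vartheta$ has a one-dimensional space of solutions bounded at $\vartheta=0$. One checks that $1/(|X|+z)$ is harmonic. Hence $h_0=c/(|X|+z)$ in this region, with $c>0$.

*The angle.* Writing $\varphi_0=|X|f_0$, we obtain on $\Sigma$

$$(\Delta_\Sigma+4)f_0=\frac{c}{1+\cos\vartheta}\,\mathbf 1_{\{\vartheta<\vartheta_0\}} .$$

The function $\cos\vartheta$ lies in the kernel of $\Delta_\Sigma+4$, so it is orthogonal to the right side. With $\tau=\cos\vartheta_0$, this reads

$$0=\int_0^{\vartheta_0}\frac{\cos\vartheta\,\sin^3\vartheta}{1+\cos\vartheta}\,d\vartheta=\int_{\tau}^1x(1-x)\,dx=\frac{(1-\tau)^2(1+2\tau)}6 .$$

Thus $\tau=-1/2$ and $r_0(z)=\sqrt3\,|z|$. This limit does not depend on the sequence, and taking $z=-1$ proves the proposition. ∎

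### 3.5 End of the proof

We first check that the body $K_*$ defined by a monotone extremal has the three properties of Theorem 2.8. Items 1 and 2 are Lemma 3.3 and Proposition 3.5.

Item 3 is invariant under dilations, so we may take $t=1$. Smoothness up to the wall is Proposition 3.2. By (2.2), $|\operatorname{curl}\mathbf u|=\rho h/2$. This equals $1/2$ on the wall and is smaller outside $K_*$. By (2.9) and Lemma 2.1,

$$J(K_*)=\frac1{4\pi}\cdot\frac{3E}4=\frac3{4\pi}\int_Sw^2=\frac34|K_*| ,$$

so that $J(K_*)/(3|K_*|)=1/4$. Also, $u_3=\varphi+\rho\varphi_\rho/2>0$ outside $K_*$.

Now let $K$ be any solution of (2.1), and put $F=\widehat K$. By Theorem 2.7, equality holds in (2.5). So $h:=h_F=G*\nu$ is an extremal; let $S$ be its contact set. The function $h$ is invariant under $O(4)$. After a translation in $z$, the barycentre of $\nu$ is therefore $0$. By Proposition 2.6, there is a monotone extremal $h^*$, with contact set $S^*$, that coincides with $h$ outside a ball.

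We claim that $h=h^*$. By analyticity, they coincide in the unbounded component $O$ of $(S\cup S^*)^c$. Suppose that a point $X\in\partial O$ lies neither in $S$ nor on the axis. Then $X\in S^*$. The function $h$ is harmonic near $X$, and $h^*$ is continuous at $X$ by Lemma 3.1. Hence

$$h(X)=h^*(X)=w(X),$$

which contradicts Proposition 2.4.

The complement of the union of $S$ and the axis is connected. It meets $O$ and, as we have just seen, does not meet $\partial O$. So it is contained in $O$. It follows that $h=h^*$ a.e. outside $S$, and that $S^*\subset S$ up to a null set.

The two extremals have the same mass, so $\int_Sw^2=\int_{S^*}w^2$ by Proposition 2.4. Thus $S=S^*$ up to a null set, and $h=w=h^*$ a.e. on $S$. This proves the claim. In particular $S=\widehat{K_*}$, where $K_*$ has properties 1–3.

It remains to compare $F$ with $S$. In the interior of $S$ we have $\nu=\rho^{-3}dX$, and $S$ is the closure of its interior. Since $\nu$ is carried by $F$, we get $S\subset F$.

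Conversely, $h<w$ outside $S$, so $F\setminus S$ is polar by (F1). Suppose that $K$ has a point outside $K_*$ and off the axis. Its connected component in $K$ meets the axis. Hence the meridian section of $K$ contains a nontrivial continuum near this point, away from $K_*$ and from the axis. The corresponding subset of $F\setminus S$ has Hausdorff dimension at least $4$, which is impossible for a polar set.

So $K\setminus K_*$ lies in the axis, and $|K_*|=V$. Finally, $\mathcal V(K)\subset\mathcal V(K_*)$ and $J(K)=J(K_*)$, so the two bodies have the same flow. This completes the proof of Theorem 2.8. ∎

## 4 Numerical results and concluding remarks

The computations of Bourot [3] and of Montenegro-Johnson and Lauga [16] give a body of aspect ratio about $2.109$, whose drag is about $0.95425$ times that of the ball of equal volume. This suggests $\kappa\approx11.16$. These computations minimize over finite-dimensional families of fore-and-aft symmetric profiles. Theorem 2.8 shows that nothing is lost by imposing this symmetry or by prescribing the tip angle. It also shows that no body with a $C^1$ boundary, and in particular no spheroid, solves (2.1). Our proofs use no numerical input and do not certify the values above.

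Two groups of questions remain open. First, we have not shown that the optimal body is unique or convex, although the computations suggest both. Uniqueness is equivalent to uniqueness of the monotone extremal of (2.3) with mass $1$.

Second, the restriction to $\mathcal O_V$ is essential to Lemma 2.1. Around a ring, the stream function takes a constant value that need not be zero. Without rotational symmetry, there is no scalar stream function. We expect that the inequality $J(K)\ge\kappa|K|^{1/3}$ holds for every compact set $K\subset\mathbb R^3$, but we have not proved it.
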